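# Paraboline Families and Zariski Density of Crystalline Points for Reductive Groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $K$ be a $p$-adic field and $G$ a split connected reductive group. We prove that the crystalline points with regular Hodge–Tate weights are Zariski dense in the framed deformation space of every $G$-valued mod $p$ Galois representation of $K$. The same holds with a fixed crystalline abelianization. There is no hypothesis on $p$, $K$, $G$ or the residual representation. The proof uses families of extensions in which the Levi part moves only by central twists.

**Contents.** 1. Introduction. 2. Families of $(\varphi,\Gamma_K)$-modules with $G$-structure. 3. Paraboline Lifts. 4. Density of Crystalline Points. Appendix A. Counting Cocycles for $p=2$.

## 1. Introduction

Fix a prime $p$ and a finite extension $K/\mathbb Q_p$ with absolute Galois group $\mathcal G$. This article proves that crystalline representations are Zariski dense in the local deformation spaces of every split connected reductive group. We first recall the problem and what is known about it.

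Let $E/\mathbb Q_p$ be a finite extension with ring of integers $\mathcal O$ and residue field $k_E$. Let $G$ be a split connected reductive group over $\mathcal O$, with derived group $G'$ and quotient map $\mathrm{ab}:G\to G/G'$. For a continuous $\bar\rho:\mathcal G\to G(k_E)$, let $R^\square_{\bar\rho}$ be the framed deformation ring and $\mathfrak X_{\bar\rho}$ its rigid generic fibre. For a lift $\psi$ of $\mathrm{ab}\circ\bar\rho$, let $\mathfrak X^\psi_{\bar\rho}$ be the subspace where $\mathrm{ab}\circ\rho=\psi$. A crystalline point is *regular* if all its Hodge–Tate cocharacters are regular.

For $G=\mathrm{GL}_n$, the density of crystalline points was studied by Colmez [Col] and Kisin [Ki] when $n=2$ and $K=\mathbb Q_p$, and then by Chenevier [Ch] and Nakamura [Na1]. They used a local form of the infinite fern of Gouvêa and Mazur [GM]. Böckle, Iyengar and Paškūnas [BIP] proved it for all $n$, $K$ and $\bar\rho$. Beyond $\mathrm{GL}_n$, the only work on density that we know is Aoki's on $\mathrm{GSp}_{2n}$ [Ao]. For general $G$, Paškūnas and Quast [PQ] determined the ring-theoretic structure of $R^\square_{\bar\rho}$, and Conti, Moakher and Quast [CMQ] studied the local geometry of the trianguline variety. Our main result is the following (see Section 4).

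**Theorem 1.1.** *Let $p$, $K$, $G$ and $\bar\rho$ be arbitrary.*

1. *The regular crystalline points are Zariski dense in $\mathfrak X_{\bar\rho}$.*
2. *For every crystalline lift $\psi$ of $\mathrm{ab}\circ\bar\rho$, they are Zariski dense in $\mathfrak X^\psi_{\bar\rho}$.*

**Corollary 1.2.** *An element of $R^\square_{\bar\rho}$ vanishing at all regular crystalline points is zero. Every lift of $\bar\rho$ to an Artinian local $\mathcal O$-algebra with residue field $k_E$ is a base change of a lift to a finite flat reduced $\mathcal O$-algebra, all of whose characteristic zero points are regular crystalline.*

Our method resembles Huang's construction of paraboline families [Hu]. There one fixes irreducible de Rham graded pieces, twists them by characters, and studies all successive extensions over the resulting parameter space. We use families of extensions twice.

In characteristic zero we apply the trianguline construction to Borel subgroups. Together with Huang's version of Berger's functor in families, it gives the following (see Theorem 2.9).

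**Theorem 1.3.** *The Zariski closure of the regular crystalline points is a union of irreducible components.*

It remains to reach every component. For this we work integrally, with a minimal parabolic subgroup containing the image of $\bar\rho$. The Levi part is now residually irreducible, and it moves by unramified central twists. We bound the excess dimension of the space of extensions by counting fixed points on flag varieties. The components are then identified using [PQ].

Several ingredients have antecedents. The tangent space argument of Section 2 follows [Ch] and [Na1], and Lemma 2.8 is a version for $G$ of a statement for $\mathrm{GL}_n$ in [Ch] and [HMS]. Emerton and Gee [EG] constructed crystalline lifts for $\mathrm{GL}_n$ by bounding the loci where $H^2$ jumps. Lin treated completely reducible representations [Li1] and arbitrary representations into particular groups (see for instance [Li2], [Li3]). As we need all $G$, Section 3 proves directly what is required. Lemma 3.1 is modelled on the dimension count for the Steinberg variety. The appendix uses variants of the Frobenius–Mednykh formula (compare [Ya]) and of the twisted Frobenius–Schur indicator [KM]. We do not treat disconnected groups.

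**Notation and convention.** Put $d=[K:\mathbb Q_p]$. Let $\varpi_K$ be a uniformizer of $K$, $q=p^f$ the order of its residue field, and $I\subset\mathcal G$ the inertia group. Fix an arithmetic Frobenius $\mathrm{Fr}$, and let $\nu:\mathcal G/I\to\hat{\mathbb Z}$ send it to $1$. We write $\omega$ for the mod $p$ cyclotomic character and put $k=\bar{\mathbb F}_p$. The group $\mathcal G$ is topologically finitely generated [NSW, 7.4.1].

We enlarge $E$ freely, which does not affect the statements on Zariski closures. The letter $\iota$ runs through the $d$ embeddings $K\to E$. Class field theory is normalized so that the cyclotomic character is $N_{K/\mathbb Q_p}(x)|N_{K/\mathbb Q_p}(x)|_p$, and this character has Hodge–Tate weight $1$. Gothic letters denote Lie algebras. We fix a faithful representation $W$ of $G_E$.

## 2. Families of $(\varphi,\Gamma_K)$-modules with $G$-structure

In this section, either $\mathfrak X=\mathfrak X_{\bar\rho}$ and $G_1=G$, or $\mathfrak X=\mathfrak X^\psi_{\bar\rho}$ and $G_1=G'$. In both cases $T_x\mathfrak X=Z^1(\mathcal G,\mathfrak g_1)$, where $\mathcal G$ acts through $\mathrm{Ad}\circ\rho_x$. Let $\mathcal Z\subset\mathfrak X$ be the reduced Zariski closure of the regular crystalline points.

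### 2.1. Spreading Out and Crystallinity

Let $\mathcal R_A$ be the relative Robba ring of $K$ over an $E$-affinoid algebra $A$. We use the following facts.

**(F1)** The functor $D_{\rm rig}$ on $A$-linear representations of $\mathcal G$ is a fully faithful exact tensor functor compatible with base change [KPX, Thm. 2.2.17]. A $(\varphi,\Gamma_K)$-module which is étale at a point lies in its image over an affinoid neighbourhood of that point [KL, Thm. 0.2].

**(F2)** Cohomology is computed by a perfect complex in degrees $[0,2]$, compatibly with base change. It satisfies Tate duality and has Euler characteristic $-d\cdot\mathrm{rank}$ [KPX, §4.4]. It can also be computed by the fibre of $\varphi-1$ on continuous $\Gamma_K$-cochains [Po]. For $\eta:K^\times\to E^\times$, one has $H^2(\mathcal R_E(\eta))=0$ unless $\eta(x)=|N_{K/\mathbb Q_p}x|_p\prod_\iota\iota(x)^{k_\iota}$ with all $k_\iota\ge1$ [KPX, Prop. 6.2.8].

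**(F3)** For $D$ crystalline over $E$, there is a functorial map $\exp^*:H^1(D)\to\mathrm{Fil}^0D_{\rm dR}(D)$ with kernel $H^1_g(D)$. The crystalline extensions form a subspace $H^1_f(D)$ of dimension $\dim H^0(D)+\dim D_{\rm dR}(D)/\mathrm{Fil}^0$. It equals $H^1_g(D)$ if $p^{-1}$ is not an eigenvalue of $\varphi$ on $D_{\rm cris}(D)$. See [Na2], [Po].

**(F4)** Berger's equivalence between filtered $\varphi$-modules and crystalline $(\varphi,\Gamma_K)$-modules [Be] extends to an exact tensor functor on filtered $\varphi$-modules over $A$, compatible with base change [Hu, §2.3].

**Definition 2.1.** For a linear algebraic group $H$ over $E$, an *$H$-module over $A$* is an exact tensor functor $D$ from $\mathrm{Rep}_E(H)$ to $(\varphi,\Gamma_K)$-modules over $\mathcal R_A$. Suppose $H=TU$, with $T$ a split torus and $U$ unipotent and normal. We say that $D$ has *parameter* $\delta:K^\times\to T(A)$ if the induced $T$-module is $\beta\mapsto\mathcal R_A(\beta\circ\delta)$.

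**Lemma 2.2.** *Let $D$ be a $G$-module over a smooth rigid space $\mathcal S$. Let $s\in\mathcal S(E)$ and $x\in\mathfrak X(E)$, and fix $D_s\cong D_{\rm rig}(\rho_x)$. If $\mathfrak X=\mathfrak X^\psi_{\bar\rho}$, assume that all fibres of $D$ have abelianization $D_{\rm rig}(\psi)$. Then there are a polydisc $\mathcal S'$ around $s$ and a morphism $j:\mathcal S'\to\mathfrak X$ with $j(s)=x$, such that the given isomorphism extends to $D|_{\mathcal S'}\cong D_{\rm rig}(j^*\rho^{\rm univ})$.*

*Proof.* By (F1), $D(W)$ comes from a Galois representation over a neighbourhood $\mathrm{Sp}\,A$ of $s$. Every representation of $G_E$ is a summand of a sum of spaces $W^{\otimes a}\otimes(W^\vee)^{\otimes b}$. By full faithfulness, $D$ therefore comes from a tensor functor to $A$-linear representations of $\mathcal G$.

The underlying $G$-torsor is smooth and is trivialized at $s$, so the trivialization extends after shrinking. We obtain $\rho_A:\mathcal G\to G(A)$ specializing to $\rho_x$. Shrink again so that, on finitely many topological generators, $\rho_A$ lies in $G(A^\circ)$ and is congruent to $\rho_x$ modulo $p$. The same then holds on all of $\mathcal G$, and the universal property gives $j$. In the second case $j$ lands in $\mathfrak X^\psi_{\bar\rho}$ because $A$ is reduced. ∎

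Let $T\subset G$ be a split maximal torus and $\lambda\in X_*(T)$. Let $U$ be the unipotent group whose roots are those positive on $\lambda$. Let $\Theta_\lambda$ be the set of differences $\theta$ of two weights of $W$ such that $\langle\theta,\lambda\rangle>0$. It contains the roots of $U$.

**Lemma 2.3.** *Let $D$ be a $TU$-module over $E$ with parameter $\delta$, where $\delta|_{\mathcal O_K^\times}=\prod_\iota\mu_\iota\circ\iota$ with $\mu_\iota\in X_*(T)$. Suppose that an integer $m\ge1$ satisfies*
$$\langle\theta,\mu_\iota\rangle\ge m,\qquad (m-1)\,\mathrm{val}(q)>\mathrm{val}\,\theta(\delta(\varpi_K))$$
*for all $\theta\in\Theta_\lambda$ and all $\iota$. Then the induced $G$-module is crystalline, with Hodge–Tate cocharacters $\mu_\iota$.*

*Proof.* For $\theta\in\Theta_\lambda$, the module $\mathcal R_E(\theta\circ\delta)$ is crystalline with $\mathrm{Fil}^0=0$. Its $H^2$ vanishes, since otherwise (F2) would give $\mathrm{val}\,\theta(\delta(\varpi_K))\ge(m-1)\mathrm{val}(q)$.

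Filter $W$ by its $\lambda$-weights. We show by descending induction that $D(W_{\ge i})$ is crystalline. The module $D(W_{\ge i}/W_{>i})$ is a direct sum of crystalline modules $\mathcal R_E(\beta\circ\delta)$. For each such $\beta$, the crystalline module $D(W_{>i})\otimes\mathcal R_E(\beta\circ\delta)^{\vee}$ is a successive extension of modules $\mathcal R_E(\theta\circ\delta)$ with $\theta\in\Theta_\lambda$. It has $\mathrm{Fil}^0=0$ and $H^2=0$, so $H^1_f=H^1$ by (F2) and (F3). This completes the induction.

As $W$ is faithful, the $G$-module is crystalline. The Hodge–Tate weights in each representation are read off from the graded pieces. ∎

### 2.2. Crystalline Families

Fix for each $\iota$ a conjugacy class of regular cocharacters. A Borel subgroup $B_\iota$ defines a filtration of this type on each representation of $G$, with $\mathrm{Fil}^0\mathfrak g=\mathfrak b_\iota$. Let $\mathrm{Fl}$ be the flag variety and $K_0$ the maximal unramified subfield of $K$.

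To an $A$-point $s=(g,(B_\iota)_\iota)$ of $G\times\mathrm{Fl}^d$ and a representation $W'$, attach
$$M_s(W')=\bigoplus_{K_0\to E}W'\otimes A .$$
Let $\varphi$ permute the summands cyclically, by the identity except at one step, where it is $g$. Thus $\varphi^f$ acts by $g$. Filter the $\iota$-summand of $M_s(W')\otimes_{K_0}K$ using $B_\iota$. By (F4) this defines a $G$-module.

By the Tannakian formalism, every filtered $\varphi$-module with $G$-structure of the given type has this form once the underlying torsors are trivialized. Hence a regular crystalline point $x$ corresponds, after enlarging $E$, to some $s=(g,(B_\iota))$.

**Definition 2.4.** The point $x$ is *generic* if $s$ can be chosen so that:

- $g$ is regular semisimple;
- $\alpha(g)\ne q^{-1}$ for every root $\alpha$;
- each $B_\iota$ is opposite to every Borel subgroup containing $g$.

Write $\mathcal T_x$ for the image of $T_x\mathcal Z$ in $H^1(\mathcal G,\mathfrak g_1)$.

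**Proposition 2.5.** *The generic points are Zariski dense in $\mathcal Z$. At every regular crystalline point, $\mathcal T_x\supset H^1_f(\mathcal G,\mathfrak g_1)$.*

*Proof.* Let $x$ correspond to $s=(g,(B_\iota))$, and apply Lemma 2.2 to the family over $\mathcal S=(gG_1\times\mathrm{Fl}^d)^{\rm an}$. Every point in the image of $j:\mathcal S'\to\mathfrak X$ is regular crystalline, so $j$ factors through $\mathcal Z$.

The conditions of Definition 2.4 hold on a nonempty Zariski open subset of the irreducible variety $gG_1\times\mathrm{Fl}^d$. They therefore hold on a Zariski dense subset of $\mathcal S'$. So $x$ lies in the closure of the generic points.

A class in $H^1_f(\mathcal G,\mathfrak g_1)$ gives a crystalline deformation of $\rho_x$ to $E[\epsilon]$. Apply $D_{\rm cris}$ and lift the trivializations of the torsors. This gives an $E[\epsilon]$-point of $\mathcal S$ at $s$. By (F1) and (F4), its image under $j$ has the given class. ∎

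### 2.3. Trianguline Families

**Lemma 2.6.** *Let $B=TU$ be a split Borel subgroup, $\delta:K^\times\to T(A)$ a continuous homomorphism, and $s$ an $E$-point of $\mathrm{Sp}\,A$. Assume $H^2(\mathcal R_E(\alpha\circ\delta_s))=0$ for every root $\alpha$ of $U$. Then every $B$-module with parameter $\delta_s$ extends, near $s$, to a $B$-module with parameter $\delta$.*

*Proof.* Shrink so that $H^2(\mathcal R_A(\alpha\circ\delta))=0$ for all $\alpha$. By (F2), specialization at $s$ is then surjective on $H^1$. It is also surjective on $0$-cochains, and hence on $1$-cocycles.

Twist $U$ by the $T$-module attached to $\delta$. Its group of $\mathcal R_A$-points is $U_\delta=\prod_\alpha\mathcal R_A(\alpha\circ\delta)$, with a polynomial group law and an action of $\varphi$ and $\Gamma_K$. Over an affine scheme, every $B$-torsor is induced from its $T$-torsor. So $B$-modules with parameter $\delta$ are given by continuous $1$-cocycles of $\varphi^{\mathbb N}\times\Gamma_K$ in $U_\delta$.

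Ordering the roots by height gives a central series of $U_\delta$ with graded pieces $\mathcal R_A(\alpha\circ\delta)$ and continuous set-theoretic sections. We construct the cocycle one step at a time. The obstruction to lifting through a step lies in $H^2(\mathcal R_A(\alpha\circ\delta))=0$. The specialization of a lift differs from the prescribed cocycle by a $1$-cocycle in $\mathcal R_E(\alpha\circ\delta_s)$. We lift this difference to $A$ and correct by it. ∎

**Proposition 2.7.** *Let $x$ be generic, attached to $(g,(B_\iota))$, and let $B$ be a Borel subgroup containing $g$. Inside $D_{\rm dR}(\mathfrak g_1)=\bigoplus_\iota\mathfrak g_1$ we have*
$$\exp^*(\mathcal T_x)\supset\bigoplus_\iota(\mathfrak b\cap\mathfrak b_\iota\cap\mathfrak g_1).$$

*Proof.* Write $B=TU$ and $T_1=T\cap G_1$. The filtration at $\iota$ is split by a cocharacter of the maximal torus $B\cap B_\iota$. As $g\in B$, the construction of $M_s$ makes sense on $\mathrm{Rep}(B)$. It gives a $B$-module $D_B$ inducing $D_{\rm rig}(\rho_x)$.

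The parameter $\delta$ of $D_B$ is crystalline, so it restricts to some $\prod\mu_\iota\circ\iota$ on $\mathcal O_K^\times$. By duality, the condition $\alpha(g)\ne q^{-1}$ gives $H^2(\mathcal R_E(\alpha\circ\delta))=0$.

For $\kappa=(\kappa_\iota)$ in a small polydisc around $0$ in $\mathfrak t_1^d$, put
$$\delta_\kappa(\varpi_K)=\delta(\varpi_K),\qquad \delta_\kappa(u)=\delta(u)\exp\Big(\sum_\iota\iota(\log u)\kappa_\iota\Big)\quad(u\in\mathcal O_K^\times).$$
By Lemmas 2.6 and 2.2, after shrinking the polydisc, $D_B$ extends to a family with parameter $\delta_\kappa$, and this family gives a morphism $j$ to $\mathfrak X$.

We claim that $j$ factors through $\mathcal Z$. Choose $\lambda\in X_*(T\cap G')$ strictly dominant for $B$. For $n$ sufficiently divisible, every $\kappa\in nX_*(T_1)^d$ lies in the polydisc, and $\delta_\kappa$ restricts to $\prod(\mu_\iota+\kappa_\iota)\circ\iota$ on units.

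Since $\delta_\kappa(\varpi_K)$ is constant, Lemma 2.3 shows that $j(\kappa)$ is regular crystalline once all $\langle\theta,\kappa_\iota\rangle$, for $\theta\in\Theta_\lambda$, exceed a fixed bound. Adding $np^a\lambda$ to each $\kappa_\iota$, with $a\to\infty$, shows that such $\kappa$ are $p$-adically dense in $nX_*(T_1)^d\otimes\mathbb Z_p$. They are therefore Zariski dense in the polydisc. This proves the claim.

A tangent vector $\kappa\in\mathfrak t_1^d$ at $0$ gives a class $c_\kappa\in H^1(D_B(\mathfrak b))$. By the claim, its image in $H^1(\mathcal G,\mathfrak g)$ belongs to $\mathcal T_x$. Its image $\bar c_\kappa$ in $H^1(D_B(\mathfrak t))=\mathrm{Hom}(K^\times,\mathfrak t)$ is the derivative of $\delta_\kappa$. This takes values in $\mathfrak t_1$ and is ramified unless $\kappa=0$.

For trivial coefficients, the kernel of $\exp^*$ consists of the unramified classes. So $\kappa\mapsto\exp^*(\bar c_\kappa)$ is a bijection onto $\bigoplus_\iota\mathfrak t_1$. Finally, $\exp^*(c_\kappa)$ lies in
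$$\mathrm{Fil}^0D_{\rm dR}(D_B(\mathfrak b))=\bigoplus_\iota(\mathfrak b\cap\mathfrak b_\iota).$$
This space projects isomorphically onto $\bigoplus_\iota\mathfrak t$, and the preimage of $\bigoplus_\iota\mathfrak t_1$ is the space in the statement. The result follows from the functoriality of $\exp^*$. ∎

### 2.4. The Closure of the Crystalline Locus

**Lemma 2.8.** *In a split reductive group over $E$, let $B'$ be a Borel subgroup opposite to every Borel subgroup containing a split maximal torus $T$. Then $\mathfrak b'=\sum_{B\supset T}(\mathfrak b\cap\mathfrak b')$.*

*Proof.* Take a minimal gallery $B_0,\dots,B_N$ of Borel subgroups containing $T$, with $B_N$ opposite to $B_0$. The only root of $B_j$ which is not a root of $B_{j-1}$ is not a root of any earlier $B_i$. Hence
$$\mathfrak b_j\cap(\mathfrak b_0+\dots+\mathfrak b_{j-1})=\mathfrak b_j\cap\mathfrak b_{j-1}.$$
Suppose the Cartan subalgebra $\mathfrak b_j\cap\mathfrak b'$ were contained in $\sum_{i<j}(\mathfrak b_i\cap\mathfrak b')$. It would then lie in $\mathfrak b_{j-1}$. But only one Borel subalgebra containing it is opposite to $\mathfrak b'$, a contradiction.

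So the partial sums increase strictly. The last has dimension at least $\dim T+N=\dim\mathfrak b'$. ∎

**Theorem 2.9.** *The space $\mathcal Z$ is a union of irreducible components of $\mathfrak X$.*

*Proof.* By Proposition 2.5, each irreducible component of $\mathcal Z$ contains a generic point $x$ at which $\mathcal Z$ is smooth. At $x$ we have $\ker\exp^*=H^1_f(\mathcal G,\mathfrak g_1)$ by (F3), and this space lies in $\mathcal T_x$.

Proposition 2.7 and Lemma 2.8, applied to $G_1$, give $\exp^*(\mathcal T_x)=\mathrm{Fil}^0D_{\rm dR}(\mathfrak g_1)$. Hence $\mathcal T_x=H^1(\mathcal G,\mathfrak g_1)$.

Conjugates of $\rho_x$ by elements near $1$ lie in $\mathcal Z$, so $T_x\mathcal Z$ also contains the coboundaries. Therefore
$$\dim_x\mathcal Z=\dim T_x\mathcal Z=\dim T_x\mathfrak X\ge\dim_x\mathfrak X,$$
and the component of $\mathcal Z$ through $x$ is a component of $\mathfrak X$. ∎

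## 3. Paraboline Lifts

The aim of this section is to place a regular crystalline point on $\mathfrak X^\psi_{\bar\rho}$ for every crystalline $\psi$. We use the following facts about a connected reductive group $H$ over $k$.

**(G1)** A subgroup normalizing a nontrivial subgroup of the unipotent radical of a Borel subgroup lies in a proper parabolic subgroup [BT].

**(G2)** Every automorphism of $H$ stabilizes a Borel subgroup [St, 7.2].

**(G3)** If a finite group of order prime to $p$ acts on a smooth variety, the fixed locus is smooth and its tangent spaces are the invariants. If it acts on $H$, the identity component of the fixed group is reductive [PY].

**(G4)** There are finitely many unipotent classes in $H$ [Lu] and finitely many nilpotent orbits in $\mathfrak h$ [Ja, 2.8].

### 3.1. Fixed Points on Flag Varieties

Let a finite cyclic group $\langle\sigma\rangle$ act on $H$. Assume it stabilizes a Borel subgroup $B=SV$ and its maximal torus $S$, where $V$ is the unipotent radical. Put $r=\dim S^\sigma$. An element $u=h\sigma$ of the coset $H\sigma\subset H\rtimes\langle\sigma\rangle$ acts on $H/B$, and we put
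$$s(u)=\dim(H/B)^u .$$

Let $\mathcal N$ be an $H$-variety with finitely many orbits. Let $\sigma'$ be an automorphism of $\mathcal N$ with $\sigma'(hy)=\sigma(h)\sigma'(y)$. For $u=h\sigma$, write $uy=h\sigma'(y)$.

**Lemma 3.1.** *For every $s\ge0$:*

1. $\dim\{u\in V\sigma: s(u)\ge s\}\le\dim V-s$;
2. $\dim\{(u,y)\in V\sigma\times\mathcal N: s(u)\le s,\ uy=y\}\le\dim V+r+s$.

*Proof.* (1) The group $V$ has finitely many orbits on $H/B$. If $x$ lies in an orbit of dimension $e$, the set of $u\in V\sigma$ fixing $x$ is empty or has dimension $\dim V-e$. So the pairs $(u,x)$ with $ux=x$ form a variety of dimension at most $\dim V$. Now project to $u$.

(2) The same argument shows that $\Omega=\{(u,y)\in H\sigma\times\mathcal N:uy=y\}$ has dimension at most $\dim H$. Let $\Omega_s$ be the set in (2), and consider
$$H\times\Omega_s\to\Omega,\qquad(h,u,y)\mapsto(huh^{-1},hy).$$
A nonempty fibre over $(u',y')$ is identified with $\{h:h^{-1}u'h\in V\sigma\}$. This set maps to $(H/B)^{u'}$, which has dimension at most $s$. Two of its elements with the same image differ by an element of $S^\sigma V$. So the fibres have dimension at most $s+r+\dim V$, which gives (2). ∎

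**Proposition 3.2.** *Let $Y$ be a $k$-scheme of finite type, $j:(V\sigma)^2\to Y$ a morphism and $N$ an integer. Suppose that for all $(u_1,u_2)$,*
$$\dim T_{j(u_1,u_2)}Y\le N+\min(\dim\mathcal N^{u_1},\dim\mathcal N^{u_2}).$$
*Then $\dim_yY\le N+r$ at every point $y$ of the image of $j$.*

*Proof.* The graph of $j$ in $(V\sigma)^2\times Y$ has conormal sheaf $j^*\Omega_Y$. Its normal cone is therefore closed in $\mathrm{Spec\,Sym}\,j^*\Omega_Y$, and it has dimension at least $2\dim V+\dim_yY$.

Partition $(V\sigma)^2$ into finitely many irreducible locally closed sets $X$ on which $s(u_1)=s_1$, $s(u_2)=s_2$ and $\dim T_{j(u_1,u_2)}Y=N+e$ are constant. It suffices to prove $\dim X+e\le2\dim V+r$.

By symmetry, assume $s_1\le s_2$. Consider the triples $(u_1,u_2,y)$ with $(u_1,u_2)\in X$ and $y\in\mathcal N^{u_1}$. They form a set of dimension at least $\dim X+e$. Applying Lemma 3.1(2) to $(u_1,y)$ and Lemma 3.1(1) to $u_2$ bounds this dimension by
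$$(\dim V+r+s_1)+(\dim V-s_2)\le2\dim V+r.\qquad∎$$

### 3.2. Spaces of Extensions

In this subsection $G$ is any connected reductive group over $k$, and $P=MU$ is a parabolic subgroup. Let $\lambda$ be the sum of the coroots of the roots of $U$. It is central in $M$ and has positive weights on $\mathfrak u$. Let $\bar\tau:\mathcal G\to M(k)$ be continuous and *irreducible*, meaning that its image lies in no proper parabolic subgroup of $M$.

Let $Y=Z^1(\mathcal G,U)$ be the functor of continuous cocycles for the action through $\bar\tau$. For $k$-algebras $R$, the groups $U(R)$ are nilpotent of bounded class and exponent. So all these cocycles factor through one finite quotient of $\mathcal G$, and $Y$ is an affine scheme of finite type. The cocharacter $\lambda$ contracts $Y$ to the trivial cocycle, which therefore lies on every irreducible component.

**Proposition 3.3.** *We have $\dim Y\le(d+1)\dim U+\dim Z(M)-\dim Z(G)$.*

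*Proof.* We may assume that $G$ is adjoint. The image of wild inertia is a normal $p$-subgroup of $\bar\tau(\mathcal G)$. By Sylow's theorem it lies in the unipotent radical of a Borel subgroup of $M$. So it is trivial by (G1).

Let $\Sigma\subset M(k)\times\mathbb F_p^\times$ be the image of $(\bar\tau,\omega)$. As it is a tame quotient of $\mathcal G$, we can write $\Sigma=\Delta\rtimes\langle\sigma\rangle$. Here $\Delta$ has order prime to $p$ and contains the image of inertia, and $\sigma$ has $p$-power order.

The group $H=Z_G(\Delta)^\circ$ is reductive by (G3). The cocharacter $\lambda$ defines a $\sigma$-stable parabolic subgroup $SV$ of $H$, with $S=Z_M(\Delta)^\circ$ and $\mathfrak v=\mathfrak u^\Delta$.

By (G2), $\sigma$ stabilizes a Borel subgroup of $S$. Its unipotent radical is normalized by $\Sigma$, so it is trivial by (G1). Thus $S$ is a torus and $SV$ is a Borel subgroup of $H$. A $\sigma$-fixed cocharacter of $S$ commutes with $\bar\tau(\mathcal G)$, so it is central in $M$ by irreducibility. Hence we are in the setting of §3.1, with $r=\dim Z(M)$.

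For $p=2$ the proof continues in Appendix A. Assume now that $p$ is odd.

The maximal pro-$p$ quotient of $\mathrm{Gal}(\bar{\mathbb Q}_p/\mathbb Q_p)$ is free of rank two [NSW, 7.5.11]. The image $F$ of $\mathcal G$ in it is open, so $F$ is free pro-$p$ of finite rank at least two. The map $\mathcal G\to\Sigma/\Delta=\langle\sigma\rangle$ is unramified, so it factors through $F$. By elementary changes of basis, choose a basis $f_1,\dots,f_n$ of $F$ all of whose members map to $\sigma$.

For $(u_1,u_2)\in(V\sigma)^2$, send $f_1$ to $u_1$ and the other $f_i$ to $u_2$. These elements generate a finite $p$-group, also for points with values in any $k$-algebra. We obtain a continuous homomorphism $\mathcal G\to F\to V\rtimes\langle\sigma\rangle$. Since $\Delta$ centralizes $V$, its $V$-component $c$ is a cocycle for $\bar\tau$. This defines $j:(V\sigma)^2\to Y$, and $j(\sigma,\sigma)$ is the trivial cocycle.

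Let $\mathfrak u_c$ denote $\mathfrak u$ with the action through $c\bar\tau$. The Euler characteristic formula and local duality give
$$\dim T_cY=\dim Z^1(\mathcal G,\mathfrak u_c)=(d+1)\dim U+\dim\mathfrak u_c(-1)_{\mathcal G}.$$
The kernel of $\mathcal G\to F$ maps onto $\Delta$, and $c$ is trivial on it. So the image of $(c\bar\tau,\omega)$ contains $\Delta$, $u_1$ and $u_2$. Put
$$\mathcal N=\{y\in\mathfrak g\text{ nilpotent}:\mathrm{Ad}(\gamma)y=\omega(\gamma)y\text{ for all }\gamma\in\Delta\}.$$
As $\omega(\sigma)=1$, the space $\mathfrak u_c(-1)_{\mathcal G}$ is a quotient of the cokernel of $u_i-1$ on the vector space $\mathfrak u\cap\mathcal N$. Its dimension is therefore at most $\dim\mathcal N^{u_i}$, for $i=1,2$.

It remains to check that $H$ has finitely many orbits on $\mathcal N$. Let $y\in\mathcal N$, with reduced stabilizer $G_y$. Then $Gy\cap\mathcal N$ is the image of $(G/G_y)^\Delta$. At each point of this fixed locus, $\mathfrak h=\mathfrak g^\Delta$ surjects onto the tangent space, by (G3). So its $H$-orbits are open, hence finite in number. By (G4) only finitely many orbits $Gy$ occur. Proposition 3.2 now applies. ∎

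### 3.3. Twisting the Levi Part

Return to $G$ over $\mathcal O$ and to $\bar\rho$. After conjugating and enlarging $E$, we may assume that a standard parabolic subgroup $P=MU$ is minimal, over $k$, among those containing the image of $\bar\rho$. The Levi part $\bar\tau$ of $\bar\rho$ is then irreducible.

Let $Z$ be the largest central torus of $M$ contained in $G'$. Put $r=\dim Z$, and note that $\lambda\in X_*(Z)$.

**Proposition 3.4.** *Let $\tau:\mathcal G\to M(\mathcal O)$ be any lift of $\bar\tau$. After enlarging $E$, there is a lift $\mathcal G\to P(\mathcal O)$ of $\bar\rho$ with Levi part $\tau z^\nu$ for some $z\in Z(\mathcal O)$.*

*Proof.* Let $\Lambda$ be the completed local ring of $Z$ at the identity of the special fibre, and let $z\in Z(\Lambda)$ be the universal point. Lifts of $\bar\rho$ to $P$ with Levi part $\tau z^\nu$ are represented by a complete local $\Lambda$-algebra $R$.

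Obstruction theory presents $R$ over $\Lambda$ with $\dim Z^1(\mathcal G,\mathfrak u)$ generators and $\dim H^2(\mathcal G,\mathfrak u)$ relations. Hence $\dim R\ge1+r+(d+1)\dim U$. We shall prove
$$\dim R\otimes_{\mathcal O}k_E\le r+(d+1)\dim U.\tag{1}$$
This gives $R[1/p]\ne0$, and a closed point of $\mathrm{Spec}\,R[1/p]$ is the required lift.

Put $\bar\Lambda=\Lambda\otimes k_E$, with maximal ideal $\mathfrak m$, and fix $m$ topological generators of $\mathcal G$. As in §3.2, the cocycles for the action through $\bar\tau z^\nu$ form a closed subscheme of $U^m$ over each $\bar\Lambda/\mathfrak m^n$. It is stable under conjugation by $Z$.

The $Z$-weight spaces of the coordinate ring of $U^m$ have finite rank, because $\lambda$ is contracting. Passing to the limit weight by weight gives a $Z$-stable closed subscheme $\mathcal Y\subset U^m_{\bar\Lambda}$ with these reductions. The ring $R\otimes k_E$ is a completed local ring of $\mathcal Y$. So (1) follows if, for each prime $\mathfrak p$ of $\bar\Lambda$, with $A=\bar\Lambda/\mathfrak p$, the fibre $\mathcal Y_{\mathfrak p}$ satisfies
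$$\dim A+\dim\mathcal Y_{\mathfrak p}\le r+(d+1)\dim U.\tag{2}$$

The group $1+\mathfrak m_A$ is torsion-free. Hence the characters $\chi$ of $Z$ with $\chi(z)=1$ in $A$ cut out a subtorus $Z_0$. As $z\in Z_0(A)$, we have $\dim A\le\dim Z_0$.

Put $G_0=Z_G(Z_0)$ and $U_0=U\cap G_0$. Over $A$, the element $z$ centralizes $U_0$. So the fixed scheme $(\mathcal Y_A)^{Z_0}$ is the constant scheme $Z^1(\mathcal G,U_0)_A$, as one checks weight by weight modulo each $\mathfrak m^n$. Proposition 3.3 for $G_0$ gives
$$\dim\mathcal Y_{\mathfrak p}^{Z_0}\le(d+1)\dim U_0+r-\dim Z_0.\tag{3}$$

Now let $\chi$ be a weight of $Z$ on $\mathfrak u$ which is nontrivial on $Z_0$. The corresponding part of the cotangent module of $\mathcal Y_A$ along the trivial cocycle has $A$-dual $Z^1(\mathcal G,\mathfrak u_\chi\otimes A)$.

Choose $\gamma\in\ker(\bar\tau,\omega)$ with $\nu(\gamma)$ a positive integer. It acts on $(\mathfrak u_\chi\otimes A)(-1)$ by the scalar $\chi(z)^{\nu(\gamma)}\ne1$. By duality, $H^2(\mathcal G,\mathfrak u_\chi\otimes A)$ is torsion. The Euler characteristic formula shows that $Z^1(\mathcal G,\mathfrak u_\chi\otimes A)$ has rank $(d+1)\dim\mathfrak u_\chi$.

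The coordinate ring of the cone $\mathcal Y_{\mathfrak p}$ is generated by homogeneous lifts of a basis of its cotangent space at the vertex. Those of nontrivial $Z_0$-weight generate the ideal of the fixed scheme, and there are $(d+1)(\dim U-\dim U_0)$ of them. Krull's theorem and (3) now give (2). ∎

### 3.4. Choosing the Levi Part

**Proposition 3.5.** *For every crystalline lift $\psi$ of $\mathrm{ab}\circ\bar\rho$, the space $\mathfrak X^\psi_{\bar\rho}$ contains a regular crystalline point.*

*Proof.* Since $\bar\tau$ is tame, $\bar\tau(I)$ is generated by a semisimple element $t$. By (G2), $\bar\tau(\mathrm{Fr})$ stabilizes a Borel subgroup of $Z_M(t)^\circ$. By (G1), $Z_M(t)^\circ$ is therefore a maximal torus, and it contains $t$. After conjugating in $M$, it is the special fibre of the standard torus $T$.

Let $w$ be the Weyl element of $\bar\tau(\mathrm{Fr})$, let $m$ be its order, and let $L/K$ be the unramified extension of degree $m$. We let $\mathcal G$ act on $T$ through $w^\nu$. Put $T'=T\cap G'$ and $X=X_*(T')$.

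Extend each $\iota$ to $L$. Let $\chi_\iota:\mathrm{Gal}(\bar K/L)\to\mathcal O^\times$ be the Lubin–Tate character equal to $\iota$ on $\mathcal O_L^\times$ and to $1$ on $\varpi_K$. For $\mu=(\mu_\iota)\in X_*(T)^d$, let $c_\mu\in Z^1(\mathcal G,T(\mathcal O))$ be the corestriction of $\prod\mu_\iota\circ\chi_\iota$. On $\mathrm{Gal}(\bar K/L)$ it is the crystalline homomorphism
$$c_\mu(\gamma)=\prod_\iota\prod_{j=0}^{m-1}(w^j\mu_\iota)\big(\chi_\iota(\mathrm{Fr}^{-j}\gamma\,\mathrm{Fr}^{j})\big),$$
with Hodge–Tate cocharacters $w^j\mu_\iota$. We choose $\mu$ in three steps.

*The abelianization.* The character $\mathrm{ab}\circ c_\mu$ equals $\prod\mathrm{ab}(\mu_\iota)\circ\iota$ on $\mathcal O_K^\times$. Crystalline characters are algebraic on units, and $X_*(T)\to X_*(G/G')$ is onto. So we can arrange $\mathrm{ab}\circ c_\mu=\psi$ on $I$.

*The reduction.* The map $h=\bar\tau\bar c_\mu^{-1}|_I$ is a Frobenius-equivariant homomorphism $I\to T'(k)$. It is thus fixed by $\Phi=qw^{-1}$, and killed by $\Phi^m-1=q^m-1$. Fix one $\iota$. As $\bar\chi_\iota|_I$ has order $q^m-1$, we can write $h=x\circ\bar\chi_\iota$ with $x\in X$ and $(\Phi-1)x\in(\Phi^m-1)X$.

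Since $\Phi-1$ is injective on $X$, we get $x=(1+\Phi+\dots+\Phi^{m-1})x'$ with $x'\in X$. Replacing $\mu_\iota$ by $\mu_\iota+x'$ achieves $\bar c_\mu=\bar\tau$ on $I$.

*The weights.* Adding elements of $(q^m-1)X$ to the $\mu_\iota$ preserves both conditions. First make each $\mu_\iota$ regular for $M$. Then add a large multiple of $(q^m-1)\lambda$. As $w\lambda=\lambda$, we obtain $\langle\theta,w^j\mu_\iota\rangle\ge2$ for all $\theta\in\Theta_\lambda$, $j$ and $\iota$. In particular the $w^j\mu_\iota$ are regular for $G$.

The homomorphisms $\bar c_\mu^{-1}\bar\tau$ and $(\mathrm{ab}\circ c_\mu)^{-1}\psi$ are now unramified. Choose $n\in N_M(T)(\mathcal O)$ whose reduction and abelianization are their respective values at $\mathrm{Fr}$. This is possible because $N_M(T)$ is smooth and $T\to G/G'$ is split surjective. Then $\tau=c_\mu n^\nu$ lifts $\bar\tau$ and has abelianization $\psi$.

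Proposition 3.4 gives a lift $\rho$ of $\bar\rho$ with Levi part $\tau z^\nu$. Its abelianization is $\psi$, since $Z\subset G'$. Its restriction to $\mathrm{Gal}(\bar K/L)$ takes values in $TU$, with parameter in $T(\mathcal O)$ and cocharacters $w^j\mu_\iota$. Lemma 2.3, applied over $L$ with the integer $2$, shows that this restriction is regular crystalline. As $L/K$ is unramified, so is $\rho$. ∎

## 4. Density of Crystalline Points

We recall the results on irreducible components that we need. Let $\mu(K)$ be the group of roots of unity of $K$.

**Theorem 4.1** ([PQ, Thms. 1.1, 1.2 and §1.2]). *The ring $R^\square_{\bar\rho}$ is reduced and $\mathcal O$-flat. Suppose that $G'$ is simply connected and $E$ is large. Then the irreducible components of $\mathrm{Spec}\,R^\square_{\bar\rho}[1/p]$ are the loci on which $\mathrm{ab}\circ\rho$ has a given restriction to $\mu_{p^\infty}(K)$. Moreover, the deformation ring with fixed abelianization is a domain.*

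By [Con, Thm. 2.3.1], the rigid generic fibres have the corresponding irreducible components.

*Proof of Theorem 1.1.* Assume first that $G'$ is simply connected. Then $\mathfrak X^\psi_{\bar\rho}$ is irreducible, so (2) follows from Theorem 2.9 and Proposition 3.5.

For (1), note that $\mu(K)$ is cyclic and that any $\iota$ is injective on it. So every homomorphism from $\mu(K)$ to a split torus has the form $a\circ\iota$ for a cocharacter $a$.

Fix a component, labelled by $\chi:\mu_{p^\infty}(K)\to(G/G')(\mathcal O)$. Choose $a$ so that $a\circ\iota$ is $\chi$ on the $p$-part of $\mu(K)$, and is the Teichmüller lift of $\mathrm{ab}\circ\bar\rho$ on the prime-to-$p$ part. Let $\psi$ be $a\circ\iota$ on $\mathcal O_K^\times$ and that Teichmüller lift on $\varpi_K$. It is a crystalline lift of $\mathrm{ab}\circ\bar\rho$, and $\mathfrak X^\psi_{\bar\rho}$ lies in the given component and meets no other. So Proposition 3.5 and Theorem 2.9 give (1).

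For general $G$, choose a central extension $1\to C\to\tilde G\to G\to1$, with $C$ a split torus and $\tilde G'$ simply connected. Let $x$ be a point of $\mathfrak X_{\bar\rho}$. By Tate's lifting theorem (see [Pa]), continuous representations of $\mathcal G$ over $\bar{\mathbb Q}_p$ lift through surjections with central torus kernel. So, after enlarging $E$, $\rho_x$ has a lift $\tilde\rho$ to $\tilde G(E)$. Its image is a compact subgroup of $\tilde G(\mathcal O)C(E)$, and therefore lies in $\tilde G(\mathcal O)$.

The deformation space of the reduction of $\tilde\rho$ maps to $\mathfrak X_{\bar\rho}$, and this map preserves regular crystalline points. By the first case, its image lies in $\mathcal Z$. Hence $x\in\mathcal Z$, which proves (1).

For (2), let $x\in\mathfrak X^\psi_{\bar\rho}$. The same argument applies once we choose $\tilde\rho$ with crystalline abelianization. The kernel of $\tilde G/\tilde G'\to G/G'$ is a torus $\bar C$, and $C\to\bar C$ is an isogeny.

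Choose a crystalline lift $\tilde\psi$ of $\psi$ to $\tilde G/\tilde G'$, and put $\eta=\mathrm{ab}(\tilde\rho)\tilde\psi^{-1}$. Modify $\tilde\psi$ by a crystalline $\bar C$-valued character so that $\eta$ is trivial on $\mu(K)$. Then $\eta$ factors through $\mathcal G^{\rm ab}/\mu(K)\cong\hat{\mathbb Z}\times\mathbb Z_p^d$, so it lifts to $C$ after enlarging $E$. Twisting $\tilde\rho$ by the inverse of this lift gives abelianization $\tilde\psi$. ∎

*Proof of Corollary 1.2.* An element vanishing at all regular crystalline points vanishes at every closed point of the Jacobson ring $R^\square_{\bar\rho}[1/p]$, by Theorem 1.1. It is zero by Theorem 4.1.

Thus the primes $\mathfrak p_x$ of the regular crystalline points have zero intersection. As $R^\square_{\bar\rho}$ is compact, every open ideal contains a finite intersection $\bigcap_i\mathfrak p_{x_i}$. The quotient $R^\square_{\bar\rho}/\bigcap_i\mathfrak p_{x_i}$ is the required algebra. ∎

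## Appendix A. Counting Cocycles for $p=2$

We finish the proof of Proposition 3.3 for $p=2$, keeping the notation $Y,\Delta,H,V,\sigma,r$ of that proof. Here $\omega=1$.

**Lemma A.1.** *Put $Y_V=Z^1(\mathcal G,V)$. Then $\dim Y\le\dim Y_V+(d+1)(\dim U-\dim V)$.*

*Proof.* Let $\mathfrak m$ be the maximal ideal, and $J$ the ideal of $Y_V$, in the local ring of $Y$ at the trivial cocycle. Modulo $\mathfrak mJ$, the image in $U/V$ of the universal cocycle is a cocycle $\mathcal G\to(\mathfrak u/\mathfrak v)\otimes J/\mathfrak mJ$. Its coefficients span $J/\mathfrak mJ$. So $J$ is generated by $\dim Z^1(\mathcal G,\mathfrak u/\mathfrak v)$ elements.

As $\Delta$ has no coinvariants on $\mathfrak u/\mathfrak v$, we have $H^2(\mathcal G,\mathfrak u/\mathfrak v)=0$. Hence this number is $(d+1)\dim\mathfrak u/\mathfrak v$. Apply Krull's theorem. ∎

We bound $\dim Y_V$ by counting points. Let $1\to Q\to\mathcal E\to\mathcal G\to1$ be an extension of profinite groups. Assume that $Q$ is a finite $2$-group on which $\mathcal E$ acts through a $2$-group. The group $\mathcal E$ acts on $\bar K$-valued characters of its finite normal subgroups by $(g\chi)(x)=g(\chi(g^{-1}xg))$.

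Let $C$ be central in $Q$ and normal in $\mathcal E$, and let $\eta:C\to\bar K^\times$ be a fixed character. A continuous homomorphic section $s:\mathcal G\to\mathcal E/C$ has a lifting obstruction $o(s)\in H^2(\mathcal G,C)$. Put
$$S(\mathcal E,C,\eta)=\sum_s\exp\big(2\pi i\ \mathrm{inv}_K\,\eta_*o(s)\big).$$

**Lemma A.2.** *We have $|S(\mathcal E,C,\eta)|\le[Q:C]^{d+1}\sum_\chi\chi(1)^{-d}$, where $\chi$ runs over the $\mathcal E$-fixed irreducible characters of $Q$ lying over $\eta$.*

*Proof.* We use induction on $[Q:C]$, the case $Q=C$ being trivial. Dividing by $\ker\eta$, we may assume $\eta$ is faithful.

Choose $A$ normal in $\mathcal E$ with $C\subset A\subset Q$ and $[A:C]=2$. It is abelian. Let $\eta_1,\eta_2$ be the two extensions of $\eta$ to $A$, and let $\mathcal E'\subset\mathcal E$ be their common stabilizer.

The group $\mathrm{Hom}(\mathcal G,A/C)$ has order $2^{d+2}$ and acts freely on sections. We have $o(bs)=o(s)+\partial_s(b)$, where $\partial_s$ is the connecting map of $0\to C\to A\to A/C\to0$, with $\mathcal G$ acting through $s$. By local duality, $\eta_*\partial_s=0$ exactly when $\eta$ has an $s(\mathcal G)$-fixed extension to $A$. Summing over orbits, only the sections with image in $\mathcal E'/C$ contribute.

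We may therefore assume that $\mathcal E'$ surjects onto $\mathcal G$, and then $S(\mathcal E,C,\eta)=S(\mathcal E',C,\eta)$. As $\eta$ is faithful, $A$ is central in $Q'=Q\cap\mathcal E'$.

Consider a section of $\mathcal E'/A$. Its terms for $\eta_1$ and $\eta_2$ cancel unless it lifts to $\mathcal E'/C$. If it lifts, it has $2^{d+2}$ lifts, and both terms equal the term of each lift. Hence
$$S(\mathcal E',C,\eta)=2^{d+1}\big(S(\mathcal E',A,\eta_1)+S(\mathcal E',A,\eta_2)\big).$$
By induction, its absolute value is at most $[Q':C]^{d+1}\sum\chi'(1)^{-d}$, summed over the $\mathcal E'$-fixed irreducible characters $\chi'$ of $Q'$ over $\eta$.

If $Q'=Q$ we are done. Otherwise $[Q:Q']=2$ and $Q$ interchanges $\eta_1$ and $\eta_2$. By Clifford theory, induction sends each $\chi'$ to an $\mathcal E$-fixed irreducible character of twice the degree, and it is at most two-to-one. So $\sum\chi'(1)^{-d}\le2^{d+1}\sum\chi(1)^{-d}$, which gives the claim. ∎

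Choose a finite field over which $H,V,\sigma$ and the irreducible components of $Y_V$ are defined. Let $\mathbb F_t$ run through its finite extensions, and put $Q=V(\mathbb F_t)$. For an odd integer $m$, let $\mathcal X_m$ be the set of complex irreducible characters of $Q$ satisfying $\chi(\sigma(x))=\chi(x^m)$ for all $x$.

**Lemma A.3.** *For fixed odd $m$, we have $\sum_{\chi\in\mathcal X_m}\chi(1)^{-2}=O(t^r)$.*

*Proof.* Let $Y'\subset V\sigma\times V^3$ be the scheme defined by
$$uxu^{-1}x^{-m}\,yzy^{-1}z^{-1}=1 .$$
It is contracted by $\lambda$ to $(\sigma,1,1,1)$. Put $j(u_1,u_2)=(u_1,1,1,u_1^{-1}u_2)$. As $m$ is odd, the cokernel of the differential of the equation at this point is the space of coinvariants of $\langle u_1,u_2\rangle$ on $\mathfrak v$.

So the tangent space has dimension at most $3\dim V+\dim\mathfrak v^{u_i}$, for $i=1,2$. Proposition 3.2, with $\mathcal N$ the nilpotent cone of $\mathfrak h$, gives $\dim Y'\le3\dim V+r$.

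An element $g\in Q$ is a commutator in $|Q|\sum_\chi\chi(g)/\chi(1)$ ways. Also $\sum_{v\in Q}\chi(vav^{-1}b)=|Q|\chi(a)\chi(b)/\chi(1)$. Hence
$$|Y'(\mathbb F_t)|=|Q|^2\sum_\chi\chi(1)^{-2}\sum_x\chi(\sigma(x))\chi(x^{-m})=|Q|^3\sum_{\chi\in\mathcal X_m}\chi(1)^{-2}.$$
The left side is $O(t^{3\dim V+r})$, and the lemma follows. ∎

**Lemma A.4.** *We have $\sum_{\chi\in\mathcal X_{-1}}\chi(1)^{-1}=O(t^r\log t)$.*

*Proof.* A character $\chi\in\mathcal X_{-1}$ is $\sigma^2$-invariant. So it extends to the character $\tilde\chi$ of a unitary representation $\pi$ of $Q\rtimes\langle\sigma^2\rangle$. Writing $\mathbb E$ for an average, we claim that
$$\big|\mathbb E_{u\in Q\sigma}\,\tilde\chi(u^2)\big|=1.\tag{4}$$

Let $J$ be the interchange of the two factors of $\pi\otimes\pi$ followed by $1\otimes\pi(\sigma^2)$. Put $\Pi(v)=\pi(v)\otimes\pi(\sigma(v))$ for $v\in Q$. Then
$$\tilde\chi((v\sigma)^2)=\mathrm{tr}(\Pi(v)J),\qquad J\Pi(v)J^{-1}=\Pi(\sigma(v)).$$
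Since $\chi\circ\sigma=\bar\chi$, the average of $\Pi$ is a projector of rank one. It commutes with the unitary operator $J$, which proves (4).

Apply Lemma 3.1, with $\mathcal N$ the unipotent variety of $H$ and $\sigma'(y)=\sigma(y)^{-1}$. It gives a constant $c\ge1$, independent of $t$ and $s$, such that
$$\#\{u\in Q\sigma:s(u)>s\}\le c|Q|t^{-s-1},\tag{5}$$
$$\#\{(u,y)\in Q\sigma\times Q:s(u)\le s,\ uy^{-1}u^{-1}=y\}\le c|Q|t^{r+s}.\tag{6}$$

Fix a degree $D$, and let $s\ge0$ be minimal with $cDt^{-s-1}\le\frac12$. Then $t^s\le2cD$. For $w\in Q\sigma^2$ put
$$g(w)=\#\{u\in Q\sigma:u^2=w,\ s(u)\le s\}.$$
By (4) and (5), every $\chi\in\mathcal X_{-1}$ of degree $D$ satisfies $|\mathbb E_w\,g(w)\tilde\chi(w)|\ge\frac12$.

By Schur orthogonality, the functions $\tilde\chi$ are orthonormal on the coset $Q\sigma^2$. Bessel's inequality therefore bounds the number of these $\chi$ by $4\,\mathbb E_w\,g(w)^2$.

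The equation $(uy)^2=u^2$ is equivalent to $uy^{-1}u^{-1}=y$. So (6) gives $\mathbb E_w\,g(w)^2\le ct^{r+s}$. There are thus at most $8c^2Dt^r$ characters of degree $D$ in $\mathcal X_{-1}$. The degrees are powers of $2$ not exceeding $|Q|$, so they take $O(\log t)$ values. ∎

*End of the proof of Proposition 3.3.* The group $\mathcal G$ acts on $Q$ through its unramified quotient $\langle\sigma\rangle$. Choose $\gamma\in\mathcal G$ mapping to $\sigma$. Choose an odd integer $m$ congruent to the value of the cyclotomic character at $\gamma$, modulo the exponent of $V(k)$. If $d=1$, we can take $m=-1$, because $\mathbb Q_2(\mu_{2^\infty})/\mathbb Q_2$ is totally ramified.

After identifying roots of unity in $\bar K$ and $\mathbb C$, every $\gamma$-fixed irreducible character of $Q$ lies in $\mathcal X_m$. Lemma A.2, with $\mathcal E=Q\rtimes\mathcal G$ and $C=1$, gives
$$|Y_V(\mathbb F_t)|\le|Q|^{d+1}\sum_{\chi\in\mathcal X_m}\chi(1)^{-d}.$$
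By Lemma A.3 if $d\ge2$, and by Lemma A.4 if $d=1$, this is $O(t^{(d+1)\dim V+r}\log t)$. The Lang–Weil estimate gives $\dim Y_V\le(d+1)\dim V+r$. Lemma A.1 completes the proof. ∎
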